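\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{Bad Reduction of Singular Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the minimal discriminant and the conductor of a curve of genus $g\ge1$ over a number field can be in terms of an arbitrary, possibly singular, plane equation. For an equation with integer coefficients of size at most $H$ and of degree at most $d$ in each variable, both are at most $d^{cg}H^{8g+4}$, with $c$ an absolute constant. The exponent $8g+4$ is optimal for every $g$. We also prove a sharp bound for the Faltings height, and an effective form of Deuring's reduction theorem whose exponent is linear in $g$ and $d$.
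\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $F\in\Z[x,y]$ be absolutely irreducible, of degree at most $d$ in each variable, with coefficients of absolute value at most $H$. Let $C$ be the smooth projective model of the curve $F=0$ and let $g$ be its genus. By a theorem of Deuring~\cite{Deu42}, for almost all primes $p$ the reduction of $F$ defines a geometrically integral curve of geometric genus $g$. One would like to know how large the remaining primes can be. More intrinsically, one asks how large the conductor, the minimal discriminant and the Faltings height of $C$ can be in terms of $d$ and $H$.

If $F$ defines a smooth projective curve, the bad primes divide its discriminant. For a singular equation this discriminant is zero. The usual substitute is the branch locus of $x\colon C\to\P^1$: one looks for the primes at which branch points collide, see~\cite[Section~3]{Ful69}. This means taking the discriminant of a discriminant, and it leads to a power of $H$ with exponent of order $d^3$, compare~\cite{BSS13}. For the irreducibility of the reduction alone, Ruppert~\cite{Rup99} obtained an exponent of order $d^2$, and for its reducedness C.~Liu~\cite{Liu26} found the optimal exponent. Neither property controls the genus.

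R\'emond~\cite{Rem10} bounded the height of the Jacobian by a multiple of the height of a projective model, with a factor which is doubly exponential in $g$. Javanpeykar~\cite{Jav14} gave bounds for the Faltings height and the discriminant which are polynomial in the Belyi degree, but the passage from an equation to a Belyi map is very costly.

In this note we find the optimal exponent of $H$ in every genus $g\ge 1$, without any assumption on the singularities.

\subsection{Discriminant, conductor and Faltings height}

Let $K$ be a number field and let $F\in K[x,y]$ be absolutely irreducible of degree at most $d$ in each variable. Let $h(F)$ be its absolute logarithmic height, formed with the Mahler measure, see~\eqref{eq:height}. In the situation above $h(F)\le\log((d+1)H)$. We assume throughout that $g\ge1$.

For a finite place $v$ let $f_v$ be the conductor exponent of the Jacobian of $C$, and let $\delta_v$ be the valuation of the discriminant of the minimal regular model, see~\ref{ss:disc}.

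\begin{thm}[see Corollary~\ref{cor:main} and Proposition~\ref{prop:sharp}]\label{thm:intro1}
There is an absolute constant $c$ such that
\[
\frac1{[K:\Q]}\sum_v f_v\log Nv\;\le\;\frac1{[K:\Q]}\sum_v \delta_v\log Nv\;\le\;(8g+4)\,h(F)+c\,g\log d .
\]
For no $g$ can the coefficient $8g+4$ be lowered, for either sum, even if one fixes $d=g+1$ and allows an arbitrary additive constant.
\end{thm}

No semistability is assumed, and wild ramification is included. The order $g\log d$ of the second term is also attained, see Example~\ref{ex:log}. Our extremal examples are defined over $\Q$ in the case of the discriminant, and over a number field depending on $g$ in the case of the conductor. The constant $c$ is effectively computable, but we have not computed it.

The proof passes through the Faltings height, which we normalize as in~\ref{ss:hodge}.

\begin{thm}[see Theorem~\ref{thm:fal} and Proposition~\ref{prop:sharp}]\label{thm:intro2}
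The stable Faltings height of the Jacobian of $C$ is at most
\[
g\,\bigl(h(F)+3\log d+\tfrac12\bigr).
\]
The coefficient $g$ of $h(F)$ is optimal for every $g$.
\end{thm}

\subsection{Reduction of the equation}

Let $Y\subset(\P^1\times\P^1)_{\sO_K}$ be the closure of the curve $F=0$. We call $v$ {\em exceptional} if the geometric fiber $Y_{\bar v}$ is not an integral curve of geometric genus $g$. This can happen at places where $C$ has good reduction.

\begin{thm}[see Theorem~\ref{thm:deuring}]\label{thm:intro3}
There is an absolute constant $c$ such that
\[
\frac1{[K:\Q]}\sum_{v\ \mathrm{exceptional}}\log Nv\;\le\;(8g+6d)\,h(F)+c\,(g+d)\log d .
\]
\end{thm}

Since $g<d^2$, the coefficient of $h(F)$ is always at most quadratic in $d$. A term linear in $g$ and a term linear in $d$ are both necessary, see Proposition~\ref{prop:sharp} and Example~\ref{ex:d}. We do not claim that $8g+6d$ is the exact value.

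\subsection{Content}

Section~\ref{sec:models} recalls what we need about regular models.

In Section~\ref{sec:adj} we write a holomorphic form on $C$ as $P\,dx/F_y$ and compare its $L^2$-norm with the Mahler measure of $P$. Averaging over the fibers of $x$ above a thin annulus gives an estimate which involves neither the singular points nor the branch points. This yields Theorem~\ref{thm:intro2}.

Section~\ref{sec:slope} concerns the slope inequality. Over function fields it is due to Cornalba--Harris~\cite{CH88} and Xiao~\cite{Xia87}. Its arithmetic version is due to Bost~\cite{Bos94}, see also~\cite{YZ13}, and it contains archimedean terms depending on the curve. We follow Bost's method, in Zhang's formulation~\cite{Zha96}, for a minimal model which need not be semistable. We bound the archimedean terms by means of the theorem of Osgood--Phillips--Sarnak.

Theorem~\ref{thm:intro3} is proved in Section~\ref{sec:deuring}. In Section~\ref{sec:sharp} we obtain extremal examples by specializing Lefschetz pencils.

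\subsection*{Notation}
We write $m=\deg_xF$ and $n=\deg_yF$, so $m,n\le d$. By $\sigma$ we denote a complex embedding. By $v$ we denote a finite place or its normalized valuation, and by $Nv$ the cardinality of its residue field.

For a non-zero complex polynomial $G$, $\log M(G)$ is the mean of $\log|G|$ over the unit torus. For a non-zero polynomial $G$ over $K$ let $v(G)$ be the minimal valuation of a coefficient, and set
\begin{equation}\label{eq:height}
h(G)=\frac1{[K:\Q]}\Bigl(\sum_\sigma\log M(\sigma G)-\sum_v v(G)\log Nv\Bigr).
\end{equation}
This is invariant under scaling $G$ and under extension of $K$. The Mahler measure is at least the absolute value of the lexicographically leading coefficient, so the product formula gives
\begin{equation}\label{eq:pos}
h(G)\ge0 .
\end{equation}
Except in Section~\ref{sec:sharp}, the constants implied by $O(\cdot)$ are absolute.

\section{Reminder on regular models}\label{sec:models}

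\subsection{The Hodge bundle}\label{ss:hodge}

Let $X$ be the minimal regular model of $C$ over $\sO_K$ and let $\omega$ be its relative dualizing sheaf. We use the following facts, see~\cite[Chapter~9]{Liu02}. As $g\ge1$, the sheaf $\omega$ has non-negative degree on every vertical curve. Every regular proper model $X'$ is obtained from $X$ by blowing up closed points. The sheaf $\omega_{X'/\sO_K}$ is the pullback of $\omega$ twisted by an effective divisor whose support is the whole exceptional locus. So the module
\[
E=H^0(X,\omega)=H^0(X',\omega_{X'/\sO_K})
\]
does not depend on the model, and on $X'$ its elements vanish along all exceptional curves.

We endow $E$ with the hermitian norms $\|\eta\|_\sigma^2=\frac i2\int_{C_\sigma}\eta\wedge\bar\eta$ and define its slope as
\[
\mu=\frac{\adeg E}{g\,[K:\Q]} .
\]
If $X$ is semistable, then $g\mu$ is the stable Faltings height of the Jacobian.

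Let $K'/K$ be a finite extension and let $0\ne\eta\in E\otimes K'$. For a finite place $w$ of $K'$ let $w(\eta)$ be the minimal valuation of a coordinate of $\eta$ in a local basis of $E$. Set
\[
h_E(\eta)=\frac1{[K':\Q]}\Bigl(\sum_\sigma\log\|\eta\|_\sigma-\sum_w w(\eta)\log Nw\Bigr).
\]
Zhang's theorem on successive minima~\cite[Theorem~5.2]{Zha95}, applied to the projective space of $E$, gives the absolute Siegel lemma
\begin{equation}\label{eq:siegel}
\inf_{0\ne\eta\in E\otimes\overline K}h_E(\eta)\le-\mu+\tfrac12\log g .
\end{equation}

\subsection{Discriminant and conductor}\label{ss:disc}

Let $r_v$ be the number of irreducible components of $X_{\bar v}$ and let $b_v$ be its first $\ell$-adic Betti number, for a prime $\ell$ invertible at $v$. Let $\mathrm{Sw}_v$ be the Swan conductor of $H^1(C_{\overline K},\Q_\ell)$. Set
\[
\delta_v=\chi(X_{\bar v})-\chi(C_{\overline K})+\mathrm{Sw}_v=(2g-b_v)+\mathrm{Sw}_v+(r_v-1).
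\]
For semistable $X$ this is the number of nodes of $X_{\bar v}$. In general it is the valuation of Deligne's discriminant, by a theorem of Saito recalled in~\ref{ss:noether}. The group $H^1(X_{\bar v},\Q_\ell)$ is the space of inertia invariants of $H^1(C_{\overline K},\Q_\ell)$, see~\cite[Section~1]{Blo87}. Hence
\begin{equation}\label{eq:cond}
\delta_v=f_v+r_v-1\ge f_v\ge0 .
\end{equation}
We write
\[
\delta=\frac1{[K:\Q]}\sum_v\delta_v\log Nv .
\]

\begin{lem}\label{lem:zero}
If $\delta_v=0$, then either $X_{\bar v}$ is smooth, or $g=1$ and $X_{\bar v}$ is a multiple of a smooth curve.
\end{lem}

\begin{proof}
We have $r_v=1$ and $b_v=2g$. Write $X_{\bar v}=e\Gamma$, where $\Gamma$ is integral of arithmetic genus $p_a$ and geometric genus $p_g$. By adjunction $g-1=e(p_a-1)$, so $p_a\le g$. Now $2g=b_v\le p_a+p_g$ forces $p_g=p_a=g$, and then $e=1$ unless $g=1$.
\end{proof}

\section{Adjoint polynomials}\label{sec:adj}

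\subsection{Finite places}

The following lemma is the integral form of classical adjunction.

\begin{lem}\label{lem:fin}
There is an injective linear map $\eta\mapsto P_\eta$ from $E\otimes K$ to the space of polynomials of degree at most $m-2$ in $x$ and at most $n-2$ in $y$ such that
\[
\eta=P_\eta\,\frac{dx}{F_y}.
\]
If $v(F)=0$ and $\eta\in E$, then $v(P_\eta)\ge0$.
\end{lem}

\begin{proof}
We work over the local ring at $v$ and scale $F$ so that $v(F)=0$. Then $Y$ is the relative Cartier divisor defined by $F$. Its relative dualizing sheaf $\omega_Y$ is the restriction of $\sO(m-2,n-2)$, and under this identification a polynomial $P$ corresponds to the form $P\,dx/F_y$. The groups $H^0$ and $H^1$ of $\sO(-2,-2)$ vanish. So $H^0(Y,\omega_Y)$ is the module of $v$-integral polynomials with the stated degree bounds.

Let $\rho\colon X'\to Y$ be a resolution of singularities. The trace map $\rho_*\omega_{X'}\to\omega_Y$ is the identity at the generic point, so it embeds $E$ into $H^0(Y,\omega_Y)$.
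\end{proof}

In particular $m,n\ge2$ and $g\le(m-1)(n-1)<d^2$. Scaling $F$ scales $P_\eta$ by the same factor. Extending the map linearly, we therefore obtain
\begin{equation}\label{eq:fin}
w(P_\eta)\ge w(F)+w(\eta)
\end{equation}
for all $0\ne\eta\in E\otimes K'$ and all finite places $w$ of $K'$.

\subsection{Archimedean places}\label{ss:arch}

In this subsection we fix a complex embedding and omit it from the notation. Let $\eta=P\,dx/F_y$ be a non-zero holomorphic form.

For all but finitely many $x\in\C$ the polynomial $F(x,\cdot)$ has $n$ distinct roots $y_1,\dots,y_n$. Set
\[
u_j=\frac{P(x,y_j)}{F_y(x,y_j)},\qquad U(x)=\Bigl(\sum_{j=1}^n|u_j|^2\Bigr)^{1/2}.
\]
The $u_j$ are the values of $\eta/dx$ on the fiber over $x$. So the integral of $U^2$ over $\C$ with respect to Lebesgue measure is $\|\eta\|^2$.

Let $\av$ denote the average with respect to Lebesgue measure over the annulus
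\[
1\le|x|\le e^{1/m}.
\]
Its area is at least $2\pi/m$. By concavity of the logarithm
\begin{equation}\label{eq:U}
\av(\log U)\le\tfrac12\log\av(U^2)\le\log\|\eta\|+\tfrac12\log\frac m{2\pi}.
\end{equation}
For a non-zero $G\in\C[x,y]$, Jensen's formula in the variable $x$ gives
\begin{equation}\label{eq:jensen}
\log M(G)\le\av\bigl(\log M(G(x,\cdot))\bigr)\le\log M(G)+\frac{\deg_xG}m .
\end{equation}

\begin{prop}\label{prop:arch}
We have $\log M(P)\le\log M(F)+\log\|\eta\|+2\log d+\frac12$.
\end{prop}

\begin{proof}
Fix $x$ as above and set $r(y)=\min_j|y-y_j|$. As $\deg_yP<n$, partial fractions and the Cauchy--Schwarz inequality give
\[
\Bigl|\frac{P(x,y)}{F(x,y)}\Bigr|=\Bigl|\sum_{j=1}^n\frac{u_j}{y-y_j}\Bigr|\le\frac{\sqrt n\,U(x)}{r(y)} .
\]
An open disc of radius $s\le1$ meets the unit circle in an arc of normalized length at most $\frac1\pi\arcsin s\le s/2$. Hence the mean of $\log(1/r)$ over the unit circle is at most
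\[
\int_0^\infty\min\bigl(1,\tfrac n2e^{-t}\bigr)\,dt=1+\log\frac n2 .
\]
It follows that
\[
\log M(P(x,\cdot))\le\log M(F(x,\cdot))+\log U(x)+\tfrac32\log n+1-\log2 .
\]
We average over the annulus. By~\eqref{eq:U} and~\eqref{eq:jensen} we get
\[
\log M(P)\le\log M(F)+\log\|\eta\|+\tfrac12\log m+\tfrac32\log n+2-\log2-\tfrac12\log2\pi .
\]
The numerical constant is smaller than $0.39$.
\end{proof}

\subsection{The Faltings height}

\begin{thm}\label{thm:fal}
We have $\mu\le h(F)+3\log d+\frac12$.
\end{thm}

\begin{proof}
For $0\ne\eta\in E\otimes\overline K$, combining~\eqref{eq:pos}, \eqref{eq:fin} and Proposition~\ref{prop:arch} gives
\[
0\le h(P_\eta)\le h(F)+h_E(\eta)+2\log d+\tfrac12 .
\]
We conclude by~\eqref{eq:siegel} and $g<d^2$.
\end{proof}

The bound of Theorem~\ref{thm:intro2} follows by applying this over a field on which $C$ has semistable reduction.

\section{The slope inequality}\label{sec:slope}

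\subsection{Statement}

The aim of this section is the following uniform version of Bost's inequality.

\begin{thm}\label{thm:slope}
For every smooth, projective, geometrically connected curve of genus $g\ge1$ over a number field,
\[
\delta\le(8g+4)\,\mu+O(g\log2g).
\]
\end{thm}

Together with Theorem~\ref{thm:fal} it implies our main estimate.

\begin{cor}\label{cor:main}
We have $\delta\le(8g+4)\,h(F)+O(g\log d)$.
\end{cor}

We use the Bergman metric on $C_\sigma$. For an orthonormal basis $\eta_1,\dots,\eta_g$ of the holomorphic forms, its area form is $\frac i2\sum_j\eta_j\wedge\bar\eta_j$, and its total area is $g$. On $\omega$ we take the corresponding norm
\[
\|\alpha\|^2=\frac{|\alpha|^2}{\sum_j|\eta_j|^2}.
\]
This is the pullback of the Fubini--Study metric under the canonical map. Thus its curvature $c_1(\omega)$ is semipositive, and the pointwise norm of a holomorphic form is at most its $L^2$-norm.

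Let $\langle\omega,\omega\rangle$ be the Deligne pairing with the induced metric~\cite{Del87}, and set
\[
\omega^2=\frac{\adeg\langle\omega,\omega\rangle}{[K:\Q]} .
\]
Since $12g-(4g-4)=8g+4$, Theorem~\ref{thm:slope} results from the next two propositions.

\begin{prop}\label{prop:chow}
We have $\omega^2\ge(4g-4)\,\mu-O(g\log2g)$.
\end{prop}

\begin{prop}\label{prop:noether}
We have $\delta+\omega^2\le12g\,\mu+O(g)$.
\end{prop}

\subsection{The canonical Chow form}

Set $D=2g-2$. Two holomorphic forms $s,t$ without common zero on $C$ define a generator $\langle s,t\rangle$ of $\langle\omega,\omega\rangle_K$. Its valuation at $v$ is the intersection number of $\dv s$ and $\dv t$ on $X$ above $v$. Its norm is given by
\begin{equation}\label{eq:pairing}
\log\|\langle s,t\rangle\|_\sigma=\int_{C_\sigma}\log\|s(z)\|\,c_1(\omega)+\sum_{z\in\dv s}\log\|t(z)\| .
\end{equation}
Extended by zero, $(s,t)\mapsto\langle s,t\rangle$ is a polynomial map $\Phi$, homogeneous of degree $D$ in each argument. It is the Chow form of the image cycle of $C$ under the canonical map, see~\cite[Section~1]{Zha96}.

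The form $\Phi$ is semistable for $\mathrm{SL}(E_K)$. Indeed, for $g=1$ it is a non-zero constant, and for $g=2$ it is the square of the determinant up to a scalar. For $g\ge3$ the cycle is a canonical curve or twice a rational normal curve. These curves are linearly semistable, the former by Clifford's theorem, and hence they are Chow semistable~\cite[Theorem~4.12]{Mum77}.

\begin{claim}\label{claim:small}
In a basis of $E$ at a finite place the coefficients of $\Phi$ are integral. In an orthonormal basis at $\sigma$ they have norm at most $g^D$.
\end{claim}

\begin{proof}
For the first assertion we pass to the strict henselization at $v$. Let $s,t$ be sections of $\omega$ without common zero on the generic fiber. Write $\dv s=Z+V$, with $Z$ horizontal and $V$ vertical. Both are effective, so
\[
\dv s\cdot\dv t=Z\cdot\dv t+V\cdot\omega\ge0 .
\]
Thus $\Phi$ takes integral values at integral points. As the residue field is infinite, its coefficients are integral.

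At $\sigma$, formula~\eqref{eq:pairing} and the semipositivity of $c_1(\omega)$ give $\|\Phi(s,t)\|\le\|s\|_\sigma^D\|t\|_\sigma^D$. Hence $\|\Phi\|\le g^D$ when all coordinates of $s$ and $t$ have absolute value one, and we apply Cauchy's estimate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chow}]
Let
\[
T\in(E^\vee)^{\otimes2D}\otimes\langle\omega,\omega\rangle
\]
be the tensor obtained by differentiating $\Phi$ exactly $D$ times in each of its two arguments. Each of its $g^{2D}$ entries is a coefficient of $\Phi$ multiplied by a positive integer at most $(D!)^2$. By Claim~\ref{claim:small}, $T$ is integral and $\|T\|_\sigma\le(D!)^2g^{2D}$.

By semistability, for some $k\ge1$ there is an $\mathrm{SL}(E_K)$-invariant linear form on $(E_K^\vee)^{\otimes2Dk}$ which does not vanish on $T^{\otimes k}$. By the first fundamental theorem of invariant theory, $g$ divides $2Dk$, and the invariant forms are spanned by the maps
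\[
(E^\vee)^{\otimes2Dk}\to(\det E^\vee)^{\otimes2Dk/g}
\]
which partition the factors into groups of $g$ and take the exterior product of each group. Such a map is defined over $\sO_K$ and has operator norm $(g!)^{Dk/g}\le g^{Dk}$.

One of these maps therefore sends $T^{\otimes k}$ to a non-zero integral section of
\[
(\det E^\vee)^{\otimes2Dk/g}\otimes\langle\omega,\omega\rangle^{\otimes k}
\]
whose norms are at most $\bigl((D!)^2g^{3D}\bigr)^k$. Taking arithmetic degrees we obtain
\[
\omega^2-2D\mu\ge-\log\bigl((D!)^2g^{3D}\bigr).\qedhere
\]
\end{proof}

\subsection{The Noether formula}\label{ss:noether}

Let $\lambda=\det R\Gamma(X,\omega)$. By duality the trace map $H^1(X,\omega)\to\sO_K$ is surjective with finite kernel. We use it to identify $\lambda_K$ with $\det E_K$, and we give $\lambda$ the resulting metric. Then
\begin{equation}\label{eq:lambda}
\adeg\lambda=\adeg E-\log\#H^1(X,\omega)_{\rm tors}\le\adeg E .
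\end{equation}
Let $A_\sigma$ be the area of $C_\sigma$ and let $\det'_\sigma$ be the zeta regularized determinant of its Laplacian. The Quillen norm on $\lambda$ is our norm multiplied by $(A_\sigma/\det'_\sigma)^{1/2}$, up to a factor $e^{O(g)}$ which depends only on normalizations.

Deligne~\cite{Del87} constructed a canonical isomorphism $\langle\omega,\omega\rangle_K\cong\lambda_K^{\otimes12}$. We need two theorems about it.
\begin{itemize}
\item[(i)] As a rational section of $\lambda^{\otimes12}\otimes\langle\omega,\omega\rangle^{-1}$ it has valuation $\delta_v$ at $v$~\cite[Theorem~1]{Sai88}.
\item[(ii)] For any conformal metric on $C_\sigma$ it is an isometry with respect to the Quillen norm, up to a constant~\cite[Th\'eor\`eme~11.4]{Del87}. The logarithm of this constant is a fixed multiple of $g-1$~\cite{GS92}.
\end{itemize}
Together they give
\begin{equation}\label{eq:noether}
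\delta+\omega^2=\frac1{[K:\Q]}\Bigl(12\adeg\lambda+6\sum_\sigma\log\frac{\det'_\sigma}{A_\sigma}\Bigr)+O(g).
\end{equation}
In our case $A_\sigma=g\ge1$. So Proposition~\ref{prop:noether} follows from~\eqref{eq:lambda}, \eqref{eq:noether} and the next lemma, whose proof is a standard heat kernel comparison.

\begin{lem}
For a conformal metric of area $g$ on a compact Riemann surface of genus $g\ge1$ we have $\log\det'\le O(g)$.
\end{lem}

\begin{proof}
Among the conformal metrics of given area, the one of constant curvature has the largest determinant~\cite[Theorem~1]{OPS88}. For $g=1$ this determinant is $\operatorname{Im}(\tau)$ times the fourth power of the absolute value of Dedekind's eta function at the period $\tau$, which is bounded.

Let $g\ge2$ and let $\zeta$ be the spectral zeta function. Multiplying the area by $a$ changes $\log\det'=-\zeta'(0)$ by $-\zeta(0)\log a$, and $\zeta(0)=(1-g)/3-1$. So we may assume that the curvature is $-1$ and that the area is $A=4\pi(g-1)$.

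Let $\theta(t)$ be the trace of the heat operator and let $p(t)$ be the value on the diagonal of the heat kernel of the hyperbolic plane. The heat kernel of the surface is a sum of positive terms indexed by the fundamental group, and the identity contributes $Ap(t)$ to $\theta(t)$. Hence $\theta-Ap$ is non-negative, and it decays exponentially in $1/t$ as $t\to0$. We have
\[
\Gamma(s)\zeta(s)=\int_0^1t^{s-1}(\theta-Ap)\,dt+\int_1^\infty t^{s-1}(\theta-1)\,dt+A\int_0^1t^{s-1}p\,dt-\frac1s .
\]
The first two integrals are entire in $s$ and non-negative at $s=0$, so their contribution to $\zeta'(0)$ is non-negative. The other two terms contribute $c_1A+c_2$, with absolute constants $c_1$ and $c_2$. Thus $-\zeta'(0)\le O(g)$.
\end{proof}

\section{Exceptional places}\label{sec:deuring}

\subsection{Adjoint polynomials at an exceptional place}

We regard $P_\eta$ as a bihomogeneous form of bidegree $(m-2,n-2)$.

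\begin{lem}\label{lem:common}
Let $v$ be exceptional, with $X_{\bar v}$ smooth and $v(F)=0$. Then there is an irreducible component $B$ of $Y_{\bar v}$ on which the reduction of $P_\eta$ vanishes for all $\eta\in E$.
\end{lem}

\begin{proof}
We work over the strict henselization at $v$. Let $\rho\colon X'\to Y$ be a resolution. Let $B$ be a component on which some $P_\eta$ does not vanish, and let $\xi$ be its generic point. Then $\eta$ generates $\omega_Y$ at $\xi$.

Over $\xi$ the map $\rho$ is the normalization, so $(\rho_*\omega_{X'})_\xi=\mathfrak c\,\omega_{Y,\xi}$, where $\mathfrak c$ is the conductor ideal. Since $\eta$ lies in this module, $\mathfrak c$ is the unit ideal. Thus $\rho$ is an isomorphism over $\xi$, and $\eta$ does not vanish along the strict transform of $B$. By~\ref{ss:hodge} this strict transform is not contracted by $X'\to X$, so it is the strict transform of $X_{\bar v}$.

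If this applied to all components, then $Y_{\bar v}$ would have a single component, of multiplicity one and of geometric genus $g$. A divisor in $\P^1\times\P^1$ has no embedded points, so $v$ would not be exceptional.
\end{proof}

\subsection{The effective reduction theorem}

For a finite set $S$ of finite places write $\deg S=[K:\Q]^{-1}\sum_{v\in S}\log Nv$.

\begin{thm}\label{thm:deuring}
The set $S$ of exceptional places satisfies
\[
\deg S\le(8g+6d)\,h(F)+O((g+d)\log d).
\]
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:zero} and~\ref{lem:common}, $S$ is the union of the following four subsets.
\begin{itemize}
\item[$S_0$:] $\delta_v>0$.
\item[$S_1$:] $X_{\bar v}$ is a non-trivial multiple of a smooth curve.
\item[$S_2$:] $X_{\bar v}$ is smooth and $x$ is non-constant on a component $B$ as in Lemma~\ref{lem:common}.
\item[$S_3$:] $X_{\bar v}$ is smooth and $y$ is non-constant on such a component.
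\end{itemize}
Corollary~\ref{cor:main} bounds $\deg S_0$. For the other sets we use the discriminant $\Disc_yF\in K[x]$ of $F$ as a binary form of degree $n$. At a complex embedding, Mahler's inequality~\cite{Mah64} reads
\begin{equation}\label{eq:mahler}
|\Disc_yF(x)|\le n^nM(F(x,\cdot))^{2n-2}.
\end{equation}

\medskip

{\em The set $S_1$.} For $v\in S_1$ all components of the fiber of every regular model are multiple. So the same holds for $Y_{\bar v}$, because $Y$ is smooth at the generic point of a reduced component. In particular the reduction of $F$ has a multiple factor of positive degree in $y$. Hence the integer $v(\Disc_yF)-(2n-2)v(F)$, which is non-negative for all $v$, is positive on $S_1$. From $h(\Disc_yF)\ge0$ and~\eqref{eq:mahler} we get
\[
\deg S_1\le(2n-2)\,h(F)+n\log n .
\]

\medskip

{\em The sets $S_2$ and $S_3$.} As $\delta\ge0$, Theorem~\ref{thm:slope} gives $\mu\ge-O(\log d)$. By~\eqref{eq:siegel} there is a non-zero $\eta\in E\otimes K'$, for some $K'$, with $h_E(\eta)\le O(\log d)$. Let
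\[
R=\Res_y(F,P_\eta)\in K'[x]
\]
be the resultant of binary forms of degrees $n$ and $n-2$. In the notation of~\ref{ss:arch} we have $R=\pm\Disc_yF\cdot u_1\cdots u_n$, so $R\ne0$. By~\eqref{eq:mahler},
\[
\log|R(x)|\le n\log n+(2n-2)\log M(F(x,\cdot))+n\log U(x).
\]
We average over the annulus. By~\eqref{eq:U} and~\eqref{eq:jensen},
\[
\log M(\sigma R)\le(2n-2)\log M(\sigma F)+n\log\|\eta\|_\sigma+O(n\log d).
\]

The resultant has degree $n-2$ in the coefficients of $F$ and degree $n$ in those of $P_\eta$. So~\eqref{eq:fin} gives
\[
w(R)-(2n-2)\,w(F)-n\,w(\eta)\ge0
\]
at all finite places $w$ of $K'$. If $w$ lies over $v\in S_2$, the left side is at least $w(\pi)$, where $\pi$ is a uniformizer at $v$. To see this, scale $F$ so that $v(F)=0$. Then $R$ is a polynomial with $v$-integral coefficients in $x$ and in the coordinates of $\eta$ in a local basis of $E$. Modulo $v$ it vanishes for all values of these coordinates in the algebraic closure of the residue field, because the two forms have the common factor $B$. So all its coefficients are divisible by $\pi$.

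Summing over all places we obtain
\[
0\le h(R)\le(2n-2)\,h(F)+n\,h_E(\eta)+O(n\log d)-\deg S_2 .
\]
Thus $\deg S_2\le(2n-2)\,h(F)+O(d\log d)$. Exchanging $x$ and $y$ gives $\deg S_3\le(2m-2)\,h(F)+O(d\log d)$. Adding the four bounds proves the theorem.
\end{proof}

\section{Lefschetz pencils and optimality}\label{sec:sharp}

In this section the implied constants may depend on the family under consideration, but not on its parameter $t$.

\subsection{The coefficient of the height}

We specialize pencils of hyperelliptic curves, which are extremal for the slope inequality over function fields, compare~\cite{CH88}.

\begin{prop}\label{prop:sharp}
For every $g\ge1$ there is a pencil $F_t=F_0+tF_1$ of bidegree $(g+1,2)$ over $\Z$, whose general member is smooth of genus $g$, with the following properties.
\begin{itemize}
\item[(i)] For a sequence of $t\in\Z$ with $h(F_t)\to\infty$ we have
\[
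\delta\ge(8g+4)\,h(F_t)-O(1),\qquad\mu\ge h(F_t)-O(1).
\]
The second inequality also holds over a field of semistable reduction.
\item[(ii)] There are a number field $K$ and a sequence of $t\in\sO_K$ with $h(F_t)\to\infty$ such that
\[
\deg\{v\mid f_v>0\}\ge(8g+4)\,h(F_t)-O(1).
\]
\end{itemize}
\end{prop}

\begin{proof}
Choose a Lefschetz pencil over $\Q$ in the very ample linear system $|\sO(g+1,2)|$ on $\P^1\times\P^1$, see~\cite[Expos\'e~XVII]{SGA7}. It has $4(g+1)$ base points. Computing the Euler characteristic of the blow-up in two ways, we see that the number of singular members is
\[
4+4(g+1)-2(2-2g)=8g+4 .
\]
Each of them has a single node. They are irreducible, since the two parts of any decomposition of a curve of bidegree $(g+1,2)$ have intersection number at least two. We choose the parameter so that the critical values $\alpha_1,\dots,\alpha_{8g+4}$ are algebraic integers, and we set $Q(t)=\prod_i(t-\alpha_i)\in\Z[t]$.

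By spreading out there is an integer $N_0\ge1$, divisible by the discriminant of $Q$, with the following property. Let $t$ be an algebraic integer with $Q(t)\ne0$, and let $v\nmid N_0$ divide $Q(t)$. Then $Y_{\bar v}$ is irreducible with one node, at which $Y$ has the \'etale local equation $z_1z_2=Q(t)$. Resolving this singularity we find
\begin{equation}\label{eq:node}
\delta_v=v(Q(t)),\qquad f_v=1 .
\end{equation}

(i) Fix $t_0\in\Z$ with $Q(t_0)\ne0$ and let $t\to\infty$ with $t\equiv t_0$ modulo $N_0Q(t_0)$. Then $Q(t)/Q(t_0)$ is an integer prime to $N_0$. By~\eqref{eq:node}, over any number field,
\[
\delta\ge\log|Q(t)/Q(t_0)|=(8g+4)\log t-O(1).
\]
Moreover $h(F_t)\le\log t+O(1)$. Now Theorem~\ref{thm:slope} gives the bound for $\mu$, and Corollary~\ref{cor:main} shows that $h(F_t)\to\infty$.

(ii) Let $K$ contain all the $\alpha_i$ and set $k=[K:\Q]$. For large $T$ consider the $t\in\sO_K$ with $T\le|\sigma t|\le2T$ for all $\sigma$. Their number has the order of $T^k$.

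A non-zero element of an ideal $\mathfrak a$ has a conjugate of absolute value at least $(N\mathfrak a)^{1/k}$. By a packing argument, $\mathfrak a$ therefore contains $O(T^k/N\mathfrak a)$ non-zero elements all of whose conjugates are bounded by $3T$. It follows that the mean over our $t$ of
\[
\sum_i\sum_v\max\bigl(0,v(t-\alpha_i)-1\bigr)\log Nv
\]
is $O\bigl(\sum_v\sum_{j\ge2}(Nv)^{-j}\log Nv\bigr)=O(1)$. Choose $t$ for which this sum is at most its mean. A place $v\nmid N_0$ divides at most one of the $t-\alpha_i$, so
\[
\deg\{v\nmid N_0\mid v(Q(t))>0\}\ge(8g+4)\log T-O(1).
\]
We conclude by~\eqref{eq:node} and $h(F_t)\le\log T+O(1)$. As before, $h(F_t)\to\infty$ by Corollary~\ref{cor:main}.
\end{proof}

This completes the proofs of Theorems~\ref{thm:intro1} and~\ref{thm:intro2}. The places constructed in the proof of (ii) are exceptional, so the coefficient in Theorem~\ref{thm:intro3} is also at least $8g+4$.

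\subsection{The dependence on the degree}

\begin{ex}\label{ex:log}
Let $p$ be an odd prime and let $F=y^2-x^p+1$ over $\Q$. Then $d=p$, $2g=p-1$ and $h(F)\le\log3$. The action of the $p$-th roots of unity on $x$ splits $H^1(C_{\overline\Q},\overline\Q_\ell)$ into $2g$ eigenlines, which the inertia group at $p$ permutes transitively. So the inertia invariants have dimension at most one, and
\[
f_p\log p\ge(2g-1)\log d .
\]
Thus the term $g\log d$ in Theorem~\ref{thm:intro1} cannot be replaced by one of smaller order.
\end{ex}

\begin{ex}\label{ex:d}
Let $r\ge g+2$ and $q(x)=\prod_{i=1}^r(x-i)$. For an integer $t>r$ the polynomial
\[
F=q(x)^2y^2-(x-t)^2(x^{2g+1}+1)
\]
is absolutely irreducible of genus $g$, with $d=2r$ and $h(F)\le2\log t+O(1)$. Every prime dividing $q(t)$ is exceptional, as the reduction of $F$ is divisible by $x-t$. By the averaging argument in the proof of Proposition~\ref{prop:sharp}, the product of these primes is at least a constant times $t^r$ for infinitely many $t$. So even for fixed $g$ the coefficient of $h(F)$ in Theorem~\ref{thm:intro3} has to be at least $d/4$.
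\end{ex}

\end{document}
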